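\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{thm}
\numberwithin{thm}{section}
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{Theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem*{question}{Question}
\newcommand{\spar}[1]{\medskip\refstepcounter{thm}\noindent\textbf{\thethm.}\label{#1}}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
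\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Jac}{Jac}

\title{Finite descent on twisted Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A curve of genus at least two over a number field is expected to have a rational point as soon as some adelic point survives descent along all finite \'etale covers, that is, as soon as it has a Selmer section. We prove this for every curve $ax^{2p}+by^{2p}+cz^{2p}=0$ over $\QQ$, where $p\ge5$ is a non-Wieferich prime, and more generally over every totally real field unramified at $p$. No hypothesis on Mordell--Weil ranks or Tate--Shafarevich groups is needed. In fact, the $p$-adic point underlying any Selmer section is rational.

The main step is an algebraicity theorem for Selmer sections of curves that carry a family of abelian varieties of $\GL_2$-type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
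\tableofcontents

\section{Introduction}

Let $X$ be a curve of genus at least two over a number field $k$. Its \'etale fundamental group is an extension
\[
1\to\pi_1(X_{\bar k})\to\pi_1(X)\to G_k\to1,
\]
and each rational point of $X$ splits this extension. In his 1983 letter to Faltings, Grothendieck predicted that, up to conjugation, there are no other splittings.

The prediction has a local half and a global half. A section $s$ is called \emph{Selmer} if, for every place $w$ of $k$, its restriction to a decomposition group at $w$ is conjugate to the section defined by a point $P_w\in X(k_w)$. For finite $w$ this point is unique. The local half says that all sections are Selmer. Our subject is the global half, which also follows from Stoll's conjecture \cite[Conjecture~9.1]{Stoll}.

\begin{conjecture}\label{conj}
Let $s$ be a Selmer section of $X$, with local points $(P_w)$. Then:
\begin{enumerate}
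\item $X(k)$ is non-empty;
\item more precisely, some $P\in X(k)$ equals $P_w$ for every finite $w$.
\end{enumerate}
\end{conjecture}

The adelic points that underlie Selmer sections are exactly those that survive descent along all finite \'etale covers \cite[Theorem~2.1]{HS}. So (1) says that finite descent is the only obstruction to the Hasse principle.

Stoll proved the conjecture for curves that map non-trivially to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups \cite[Theorem~8.6]{Stoll}. Part (1) has been checked by computer for many individual curves \cite{BrS}. For an arbitrary curve over a field with no CM subfield, Betts and Stix showed that $P_w$ takes only finitely many values for each finite $w$ \cite{BS}, but their method does not show that these values are algebraic. The difficulty appears already for the twists of a single curve, whose Jacobians have ranks that we cannot control.

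\begin{question}
Is there a projective hyperbolic curve for which Conjecture~\ref{conj}(1) can be proved across a whole family of twists, with no knowledge of their Mordell--Weil groups?
\end{question}

We answer this for the diagonal twists of Fermat curves of degree $2p$.

\begin{Theorem*}[See \ref{main} and \ref{cor:hasse} below]
Let $p\ge5$ be a prime with $2^{p-1}\not\equiv1\pmod{p^2}$. Let $k$ be a totally real field with a place $\fp\mid p$ that is unramified over $\QQ$, and let
\[
X\colon\quad ax^{2p}+by^{2p}+cz^{2p}=0,\qquad a,b,c\in k^\times .
\]
Then $P_\fp\in X(k)$ for every Selmer section of $X$. In particular, $X$ has a Selmer section if and only if it has a rational point.
\end{Theorem*}

The only primes known to violate the congruence condition are $1093$ and $3511$. Concretely, the theorem says that each of these curves either has a rational point, or has a finite \'etale Galois cover none of whose twists is everywhere locally soluble.

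The theorem rests on a general statement. Call an abelian variety of $\GL_2$-type over a local field \emph{supercuspidal} if its two-dimensional $\ell$-adic representations, for $\ell$ prime to the residue characteristic, are absolutely irreducible.

\begin{Theorem*}[See \ref{alg} below]
Let $X$ be a curve over a totally real field $F$, and let $\cB\to X$ be an abelian scheme of $\GL_2$-type with infinite geometric monodromy. Let $s$ be a Selmer section, and suppose that $\cB_{P_v}$ is supercuspidal for some finite place $v$. Then $P_v$ is algebraic over $F$.
\end{Theorem*}

The hypothesis at $v$ is used twice. First, with potential automorphy, it shows that the Galois representation $s^*V_\ell\cB$ comes from an abelian variety $B$ over $F$. Thus $\cB_{P_v}$ and $B$ have isomorphic Tate modules over $F_v$. Over a local field this is usually far from implying that they are isogenous, since the two can differ by an element of the centraliser of Frobenius. At a supercuspidal place the relevant centraliser consists of scalars. This is the second use, and it produces an isogeny.

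On the Fermat curve we use the Prym varieties of the curves
\[
Y^p=\frac{u(u-1)}{(u-t)^2},\qquad Z^2=u,\qquad\text{where}\quad t=-\frac{ax^{2p}}{cz^{2p}} .
\]
A congruence modulo $2$ shows that the resulting family is supercuspidal above $p$, at every local point, provided that $4ab/c^2$ is not a $p$-th power there. Permuting $a,b,c$ cyclically gives three such quantities. Their product is $64$, so one of them works unless $p$ is a Wieferich prime. Finally, Torelli's theorem and a congruence modulo $(1-\zeta_p)^2$ show that the algebraic point $P_\fp$ is rational.

\subsection{Further discussion}

Helm and Voloch \cite{HV} were the first to use modularity to study finite descent, for integral points on twists of modular curves. The method was developed by Stix \cite{Stix}, Patrikis, Voloch and Zarhin \cite{PVZ}, and Baldi and Grossi \cite{BG}. In those works the abelian variety attached to a section is itself a point of the moduli space under study. Here the Fermat curve only maps to a curve inside a larger moduli space, and the problem is to show that $B$ lands on that curve.

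Alp\"oge \cite{Alp} used potential modularity and a hypergeometric family over a projective curve to bound the heights of rational points on $x^6+4y^3=a^2$. Height bounds concern points already known to be rational, and do not bear on Conjecture~\ref{conj}. The existence of $B$ is a case of the Fontaine--Mazur conjecture due to Taylor and Snowden \cite[Corollary~1.1.2]{Sno}; we include its deduction from published results. The role of the centraliser of Frobenius is familiar from the work of Lawrence and Venkatesh \cite{LV}.

The exponents of our family form one of the standard quadruples of Aoki and Shioda \cite{AS}. Congruences between hypergeometric families go back to Darmon \cite{Dar}. Supercuspidal local types, along with a Wieferich condition, appear for other hypergeometric families in \cite{MPV}.

We do not prove Conjecture~\ref{conj}(2) for all of our curves. We obtain it when every rational point has $xyz=0$, and then also for every curve that maps onto $X$ (Corollary~\ref{cor:covers}). In general we control only the component $P_\fp$. The method says nothing about Fermat curves of prime degree.

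\subsection*{Structure and outline}
Sections \ref{s:gl2} and \ref{s:local} collect what we need about abelian varieties. Section~\ref{s:alg} proves the algebraicity theorem, Section~\ref{s:family} studies the Prym family, and Section~\ref{s:main} proves the main theorem.

\subsection*{Notations and conventions}
Curves are smooth, projective and geometrically connected. For an abelian variety $A$ we write $TA=\varprojlim A[n]$ and $V_fA=TA\otimes\QQ$, and $V_\ell A$ for the $\ell$-adic part of $V_fA$. We put $\Hom^0=\Hom\otimes\QQ$. An action of a number field $L$ is a homomorphism $L\to\End^0(A)$. For an embedding $\lambda\colon L\to\Qb_\ell$ we then set
\[
V_\lambda A=V_\ell A\otimes_{L\otimes\QQ_\ell,\lambda}\Qb_\ell .
\]
A representation \emph{occurs in} $A$ if it embeds in $V_\ell A\otimes\Qb_\ell$. The cyclotomic character has Hodge--Tate weight $1$.

\section{Preliminaries: Abelian varieties of $\GL_2$-type}\label{s:gl2}

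\spar{p:gl2}
An abelian variety or abelian scheme $B$ is \emph{of $\GL_2$-type} if it is equipped with an action, defined over the base, of a number field $L$ with $[L:\QQ]=\dim B$. Each $V_\lambda B$ then has dimension two. We may enlarge $L$ to $L'$ by passing to $B\otimes_LL'$, which is isogenous to a power of $B$.

Suppose that the base is a $q$-adic field and that $B$ has potentially good reduction. The Weil group acts on $V_\ell B$, for $\ell\neq q$, through quasi-isogenies of the reduction \cite[\S2]{ST}. Hence the trace of any element of the Weil group on $V_\lambda B$ is $\lambda(e)$, for some $e\in L$ that does not depend on $\lambda$.

We also use Faltings' theorem \cite[Chapter~VI]{FW}. For an abelian variety $A$ over a finitely generated field of characteristic zero, the Galois module $V_\ell A$ is semisimple, and its endomorphism algebra is $\End^0(A)\otimes\QQ_\ell$.

\begin{lemma}\label{cut}
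Let $A$ be an abelian variety over a finitely generated field of characteristic zero, and let $\rho$ be an irreducible two-dimensional representation occurring in $A$. For every sufficiently large number field $L\subset\Qb_\ell$, there is an isogeny factor $B$ of a power of $A$, of $\GL_2$-type with coefficients in $L$, such that $V_\lambda B\cong\rho$ for the inclusion $\lambda\colon L\to\Qb_\ell$.
\end{lemma}

\begin{proof}
Let $L$ split the semisimple algebra $\End^0(A)$. By Faltings' theorem, some primitive idempotent $e\in\End^0(A)\otimes L$ cuts out a copy of $\rho$ in $V_\ell A\otimes\Qb_\ell$. Take $B=e(A\otimes L)$.
\end{proof}

\begin{definition}
Let $B$ be of $\GL_2$-type over a $q$-adic field. We call $B$ \emph{supercuspidal} if $V_\lambda B$ is irreducible for some $\lambda\colon L\to\Qb_\ell$ with $\ell\ne q$.
\end{definition}

\begin{lemma}\label{sc}
If $B$ is supercuspidal, then it has potentially good reduction, and $V_\lambda B$ is irreducible for every $\lambda$ with $\ell\neq q$. The image of Galois in $\PGL(V_\lambda B)$ is finite, of order independent of $\lambda$.
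\end{lemma}

\begin{proof}
The rational character group of the toric part of the semistable reduction is an $L$-vector space of dimension at most one. If it were non-zero, it would give a Galois-stable line in every $V_\lambda B$. So the reduction is potentially good.

By paragraph~\ref{p:gl2}, the representations $V_\lambda B$ of the Weil group have the same character, once their coefficient fields are identified over $L$. One is irreducible, so they are all isomorphic. Inertia acts through a finite group. Therefore a power of a Frobenius element is central in the image, and it is scalar by Schur's lemma.
\end{proof}

\section{Preliminaries: An isogeny theorem over local fields}\label{s:local}

\begin{proposition}\label{isog}
Let $A_1$ and $A_2$ be abelian varieties with actions of $L$ and with potentially good reduction, over a $q$-adic field with absolute Galois group $G$. Let $R\subseteq\End^0_L(A_2)$ be an $L$-subalgebra. Assume that:
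\begin{enumerate}
\item $V_\ell A_1\cong V_\ell A_2$ as $(L\otimes\QQ_\ell)[G]$-modules, for every prime $\ell$, including $\ell=q$;
\item $\dim\End_G(V_\lambda A_2)=\dim_LR$ for some $\lambda\colon L\to\Qb_\ell$ with $\ell\neq q$.
\end{enumerate}
Then there is an $L$-linear quasi-isogeny $\phi\colon A_1\to A_2$ such that, for every prime $\ell$,
\[
\Hom_{L,G}(V_\ell A_1,V_\ell A_2)=(R\otimes\QQ_\ell)\,\phi .
\]
\end{proposition}

\begin{proof}
Choose a finite Galois extension, with group $\Gamma$, over which both varieties have good reduction. Let $\cA_i$ be the N\'eron models over its ring of integers, and let $\bar A_i$ be their special fibres. The group $\Gamma$ acts semilinearly on these. Put
\[
H_{ij}=\Hom^0_L(\bar A_i,\bar A_j)^\Gamma .
\]
We apply Tate's isogeny theorem over finite fields \cite{Tate66} and take $\Gamma$-invariants. For $\ell\ne q$ this gives
\[
H_{ij}\otimes\QQ_\ell=\Hom_{L,G}(V_\ell A_i,V_\ell A_j).
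\]
Reduction embeds $R$ in $H_{22}$, and (2) shows that $R=H_{22}$. By (1), $H_{12}\otimes\QQ_\ell$ contains an isomorphism. This is a Zariski-open condition, so $H_{12}$ contains a quasi-isogeny $h$. Thus $H_{12}=Rh$.

It remains to lift $h$. Tate's isogeny theorem at $q$ \cite[Part~II]{WM} gives
\[
H_{12}\otimes\QQ_q=\Hom^0_L(\bar A_1[q^\infty],\bar A_2[q^\infty])^\Gamma .
\]
His theorem on $q$-divisible groups \cite[Theorem~4]{Tate67} gives
\[
\Hom_{L,G}(V_qA_1,V_qA_2)=\Hom^0_L(\cA_1[q^\infty],\cA_2[q^\infty])^\Gamma .
\]
Reduction embeds the second space in the first as an $(R\otimes\QQ_q)$-submodule. By (1), this submodule contains a quasi-isogeny, which must be $rh$ for a unit $r\in R\otimes\QQ_q$. So the two spaces are equal.

A non-zero multiple of $h$ is therefore a homomorphism $\bar A_1\to\bar A_2$ that lifts on $q$-divisible groups. By the Serre--Tate theorem \cite[Theorem~1.2.1]{Katz} and formal GAGA, it lifts to a homomorphism $\cA_1\to\cA_2$. Since reduction is injective on homomorphisms, the lift is $L$-linear and $\Gamma$-invariant. It descends to the required $\phi$.
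\end{proof}

\section{Selmer sections with a supercuspidal place}\label{s:alg}

\spar{p:paths}
Let $X$ be a curve over a number field $F$, let $s$ be a Selmer section, and let $v$ be a finite place. Fix $\bar F\subset\bar F_v$, and write $G_v=G_{F_v}$. We take $P=P_v$ as base point, and conjugate $s$ so that $s|_{G_v}$ is the section defined by $P$. For an abelian scheme $\cB\to X$, the section $s$ then gives an action of $G_F$ on $T\cB_P$ that extends the natural action of $G_v$. We denote this Galois module by $s^*T\cB$.

Suppose that $P\in X(\bar F)$, and let $\sigma\in G_F$. For each finite \'etale cover $X'\to X$, we have bijections $\sigma\colon X'_P\to X'_{\sigma P}$ and $s(\sigma)\colon X'_P\to X'_P$. The composite
\[
\gamma_\sigma=s(\sigma)\circ\sigma^{-1}\colon X'_{\sigma P}\to X'_P
\]
is natural in $X'$, and is the identity on constant covers. So $\gamma_\sigma$ is an \'etale path from $\sigma P$ to $P$ in $X_{\bar F}$.

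We say that a path is \emph{algebraic for $\cB$} if transport along it, on $V_f\cB$, is induced by a quasi-isogeny between the fibres at its endpoints. Such a path is also algebraic for every isogeny factor of a power of $\cB$ over $X_{\bar F}$.

\begin{theorem}\label{alg}
Let $F$ be totally real, and let $\cB\to X$ be an abelian scheme of $\GL_2$-type whose geometric monodromy group is infinite. Let $s$ be a Selmer section such that $\cB_{P_v}$ is supercuspidal. Then $P_v\in X(\bar F)$, and every path $\gamma_\sigma$ is algebraic for $\cB$.
\end{theorem}

The proof occupies paragraphs \ref{p:hyp}--\ref{p:end}. We use the following case of a theorem of Barnet-Lamb, Gee, Geraghty and Taylor \cite[Theorem~C and Lemma~1.4.3]{BLGGT}.

\begin{theorem}\label{pa}
Let $F$ be totally real, and let $\ell\ge7$ be unramified in $F$. Let $\rho\colon G_F\to\GL_2(\Qb_\ell)$ be totally odd, unramified almost everywhere, and crystalline above $\ell$ with Hodge--Tate weights $\{0,1\}$ at every embedding. Suppose that $\bar\rho|_{G_{F(\zeta_\ell)}}$ is irreducible. Then $\rho$ becomes automorphic over a finite, Galois, totally real extension of $F$.
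\end{theorem}

\spar{p:hyp}
\textbf{Local properties.}
Write $\rho_\lambda=s^*V_\lambda\cB$. At each place $w$ it restricts to $V_\lambda\cB_{P_w}$. Since $X$ is proper, $\cB_{P_w}$ has good reduction for all $w$ outside a finite set $S$.

At a real place $w$, complex conjugation acts $L$-linearly on the homology of $\cB_{P_w}$, and exchanges the two Hodge summands. So it has determinant $-1$ on each $V_\lambda$, and each embedding of $L$ occurs exactly once in the Lie algebra. The latter property holds for all fibres of $\cB$, because $X$ is geometrically connected. Hence $\rho_\lambda$ is totally odd, with Hodge--Tate weights $\{0,1\}$ at every embedding.

Let $q$ be the residue characteristic of $v$, and let $N$ be the order of the projective image in Lemma~\ref{sc}. Choose a prime $\ell\equiv1\pmod{8q}$ that is unramified in $F$, does not divide $N$, and lies below no place of $S$. Choose $\lambda\colon L\to\Qb_\ell$ and put $\rho=\rho_\lambda$.

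Up to scalars, $\rho(G_v)$ is an irreducible finite subgroup of $\SL_2$ of order prime to $\ell$. So $\bar\rho|_{G_v}$ is irreducible. Suppose that $\bar\rho|_{G_{F(\zeta_\ell)}}$ were reducible. It cannot be scalar, since $F(\zeta_\ell)/F$ is cyclic. So it is a sum of two distinct characters, and $\bar\rho$ becomes reducible over the quadratic subextension $F(\sqrt\ell)$. But $\ell$ is a square in $F_v$, so $G_v\subset G_{F(\sqrt\ell)}$. This is a contradiction.

\spar{p:av}
\textbf{A global abelian variety.}
By Theorem~\ref{pa}, $\rho$ becomes automorphic over a totally real Galois extension $F'/F$. It remains irreducible over $F'$. Indeed, a one-dimensional constituent would be a Hodge--Tate character of a totally real field, hence a power of the cyclotomic character up to finite order, and its Frobenius values cannot have weight one.

Let $F''$ be the fixed field of a decomposition group at $v$ in $\Gal(F'/F)$. That group is soluble, so $\rho|_{G_{F''}}$ is automorphic by soluble descent \cite[Lemma~2.2.2]{BLGGT}. It corresponds to a Hilbert newform of parallel weight two. The field $F''$ has a place $v''$ with completion $F_v$, and the newform is supercuspidal at $v''$ by local--global compatibility \cite[Theorem~2.1.1]{BLGGT}.

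There is a quaternion algebra over $F''$ that is split at exactly one real place and at all finite places other than $v''$. By Jacquet--Langlands, the newform transfers to it. By Carayol \cite{Car}, $\rho|_{G_{F''}}$ occurs, up to a character of finite order, in the Jacobian of a corresponding Shimura curve. Taking a Weil restriction, we see that $\rho$ occurs in an abelian variety over $F$.

We now apply Lemma~\ref{cut}, enlarging $L$ if necessary. This gives an abelian variety $B/F$ of $\GL_2$-type, with coefficients in $L$, such that $V_\lambda B\cong\rho$.

For almost all $w$, the Frobenius traces of $B$ and of $\cB_{P_w}$ are elements of $L$ that agree under $\lambda$. So they are equal. By Chebotarev's theorem, $\rho_{\lambda'}$ and $V_{\lambda'}B$ have the same character for every $\lambda'$. Since $\rho$ is irreducible, Faltings' theorem shows that $\End_L^0(B)=L$, and hence that every $V_{\lambda'}B$ is irreducible. We obtain $L$-linear, $G_F$-equivariant isomorphisms
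\[
\iota_{\ell'}\colon s^*V_{\ell'}\cB\xrightarrow{\ \sim\ }V_{\ell'}B
\]
for all primes $\ell'$, including $\ell'=q$.

\spar{p:end}
\textbf{Conclusion.}
Put $P=P_v$. By Lemma~\ref{sc}, Proposition~\ref{isog} applies to $\cB_P$ and $B_{F_v}$ with $R=L$. It gives a quasi-isogeny $\phi\colon\cB_P\to B_{F_v}$ such that each $\iota_{\ell'}$ is a multiple of $\phi$ by a unit of $L\otimes\QQ_{\ell'}$. Therefore
\[
\phi\circ s(\sigma)=\sigma\circ\phi\quad\text{on }V_f\cB_P,\qquad\text{for all }\sigma\in G_F .
\]

If $P$ were transcendental, the generic fibre of $\cB$ would become isogenous to $B$ over a finite extension of $F(X)$. Its geometric monodromy would then be finite. So $P\in X(\bar F)$, and $\phi$ is defined over $\bar F$.

Now $s(\sigma)=\gamma_\sigma\circ\sigma$ and $\sigma\circ\phi={}^\sigma\phi\circ\sigma$. Hence transport along $\gamma_\sigma$ is the quasi-isogeny $\phi^{-1}\circ{}^\sigma\phi$. Theorem~\ref{alg} is proved. \qed

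\section{A Prym family over the Fermat curve}\label{s:family}

\spar{p:curves}
Fix a prime $p\geq5$, and put $E=\QQ(\mu_p)$. Let $U=\PP^1\smallsetminus\{0,1,\infty\}$, with coordinate $t$. Let $C_t$ be the curve defined by
\[
Y^p=f_t(u):=\frac{u(u-1)}{(u-t)^2},\qquad Z^2=u .
\]
It is a cover of the $u$-line with group $\mu_p\times\mu_2$, branched at $0$, $1$, $t$ and $\infty$. At these points, the orders of vanishing of $(f_t,u)$ modulo $(p,2)$ are respectively
\begin{equation}\label{types}
(1,1),\qquad(1,0),\qquad(-2,0),\qquad(0,1).
\end{equation}
The curves $C_t$ form a smooth family over $U_{\ZZ[1/2p]}$.

Let $D_t=C_t/\mu_2$, and let $A_t$ be the Prym variety of $C_t\to D_t$. Then $\Jac C_t$ is isogenous to $A_t\times\Jac D_t$, in families. Since $C_t/\mu_p$ is rational, $\mu_p$ induces an action of $E$ on these abelian varieties, defined over $\QQ(\mu_p)$. The genera of $C_t$ and $D_t$ are $3(p-1)/2$ and $(p-1)/2$. So the homology of $A_t$ has dimension two over $E$, and that of $D_t$ has dimension one.

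\begin{lemma}\label{hodge}
Each embedding of $E$ occurs exactly once in $H^0(A_t,\Omega^1)$.
\end{lemma}

\begin{proof}
By \eqref{types} and the Chevalley--Weil formula, the multiplicities are
\[
-1+\langle\alpha+\tfrac12\rangle+\langle\alpha\rangle+\langle-2\alpha\rangle+\tfrac12,
\]
where $\alpha=j/p$ with $p\nmid j$, and $\langle\cdot\rangle$ is the fractional part. Since $\langle\alpha\rangle+\langle\alpha+\frac12\rangle=\langle2\alpha\rangle+\frac12$, this equals $1$.
\end{proof}

\begin{lemma}\label{mono}
On each $E$-eigenspace of the homology of $A_t$, the local monodromies $T_0$, $T_1$, $T_\infty$ have eigenvalues
\[
\{1,-\xi\},\qquad\{1,\xi\},\qquad\{\xi^{-2},-1\}
\]
for a primitive $p$-th root of unity $\xi$. In a suitable basis,
\[
T_0=\begin{pmatrix}1&0\\0&-\xi\end{pmatrix},\qquad
T_1=\begin{pmatrix}2\xi-1&-2(\xi-1)^2\\1&2-\xi\end{pmatrix}.
\]
The monodromy group is infinite, and each of its subgroups of finite index is irreducible.
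\end{lemma}

\begin{proof}
With $\alpha=j/p$, the periods of $Y^{-j}Z^{-1}du$ are the Euler integrals
\[
\int u^{-\alpha-1/2}(u-1)^{-\alpha}(u-t)^{2\alpha}\,du .
\]
They span the solutions of the irreducible hypergeometric equation with parameters $(-2\alpha,-\frac12;\frac12-\alpha)$. Its exponents are $\{0,\alpha+\frac12\}$, $\{0,1+\alpha\}$ and $\{-2\alpha,-\frac12\}$. This gives the eigenvalues.

Now diagonalise $T_0$. The traces of $T_1$ and $T_0T_1$ are $1+\xi$ and $\xi^2-1$, which determines the diagonal of $T_1$. The determinant $\xi$ then determines the product of the other two entries. Rescaling a basis vector gives the stated form.

The commutator of $T_0$ and $T_1$ has trace $2-2(\xi-\xi^{-1})^2>2$, so the group is infinite even modulo scalars. If a subgroup of finite index were reducible, the group would therefore preserve a pair of lines. One of $T_0$ and $T_1$ would exchange them, and so have trace zero. Neither does.
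\end{proof}

\begin{lemma}\label{scalar}
Let $g\in\pi_1(U_{\Qb})$ have winding numbers $i$ about $0$ and $j$ about $1$. If $g$ acts on $V_pA_t$ by an element of $E$, then $i$ is even and $i\equiv3j\pmod p$.
\end{lemma}

\begin{proof}
Modulo $(\xi-1)^2$, the matrices of Lemma~\ref{mono} are lower triangular, and $2\xi-1\equiv\xi^2$ and $2-\xi\equiv\xi^{-1}$. So the diagonal entries of $g$ are congruent to $\xi^{2j}$ and $(-\xi)^i\xi^{-j}$. If $g$ is scalar, then $(-1)^i\xi^{i-3j}\equiv1$. The class of $-\xi$ has order $2p$ modulo $(\xi-1)^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{cong}
Let $\tau\colon E\to\Qb_2$ be an embedding. On $\pi_1(U_E)$, the trace of $V_\tau A_t$ reduces to $1+\eta$, where $\eta\colon\pi_1(U_E)\to\overline\FF_2^\times$ is a Kummer character of order $p$ attached to $d=4t(1-t)$.
\end{lemma}

\begin{proof}
By Chebotarev's theorem, it suffices to consider the Frobenius element of a closed point $t\in U(\FF_q)$, where $q\equiv1\pmod{2p}$. Let $\varphi$ be the quadratic character of $\FF_q$. Let $\chi$ be the $p$-th power residue character, viewed in $\Qb_2$ through $\tau$ or $\bar\tau$ according to conventions. The trace is
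\[
-\sum_{u\in\FF_q\smallsetminus\{0,1,t\}}\chi(f_t(u))\,\varphi(u).
\]
Modulo $2$ we may drop the sign and the factor $\varphi(u)$.

For $\kappa\in\FF_q^\times$, the equation $f_t(u)=\kappa$ is a quadratic equation with discriminant $1-d\kappa$. It has $1+\varphi(1-d\kappa)$ solutions in $\PP^1(\FF_q)$. Since $f_t(\infty)=1$, we find
\[
1+\sum_{u\in\FF_q\smallsetminus\{0,1,t\}}\chi(f_t(u))
=\sum_{\kappa\ne0}\chi(\kappa)\varphi(1-d\kappa)
\equiv\sum_{\kappa\ne0,\,1/d}\chi(\kappa)=-\chi(d)^{-1}
\]
modulo $2$. So the trace reduces to $1+\chi(d)^{-1}$.
\end{proof}

\spar{p:fermat}
Let $F$ be a totally real field containing $\zeta_p+\zeta_p^{-1}$, and put $K=F(\zeta_p)$. Let $X/F$ be the curve $ax^{2p}+by^{2p}+cz^{2p}=0$. We map $X$ to $\PP^1$ by
\[
t=-\frac{ax^{2p}}{cz^{2p}},\qquad\text{so that}\qquad1-t=-\frac{by^{2p}}{cz^{2p}} .
\]
Geometrically, this is the $(\ZZ/2p)^2$-cover obtained by adjoining $2p$-th roots of $t$ and $1-t$. We call the points above $0$, $1$ and $\infty$ \emph{cusps}. They are the points with $xyz=0$.

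By Lemma~\ref{mono}, each local monodromy has order dividing $2p$. By the criterion of N\'eron--Ogg--Shafarevich, the pullback of $A_t$ extends to an abelian scheme $\cA\to X$. The polarisation and the action of $E$ extend with it. Note that
\begin{equation}\label{const}
4t(1-t)=\frac{4ab}{c^2}\cdot\Bigl(\frac{xy}{z^2}\Bigr)^{2p}.
\end{equation}

The scheme $\cA$ is of $\GL_2$-type over $K$, but not over $F$. We repair this by a twisting argument like the one that Ribet used for $\QQ$-curves \cite{Rib}.

\begin{proposition}\label{family}
There is an abelian scheme $\cB\to X$ of $\GL_2$-type, defined over $F$, with the following properties.
\begin{enumerate}
\item Over $X_{\bar F}$, each of $\cA$ and $\cB$ is an isogeny factor of a power of the other.
\item Let $v\mid p$ be a place of $F$ that does not split in $K$, and suppose that $4ab/c^2\notin K_v^{\times p}$. Then $\cB_P$ is supercuspidal for every $P\in X(F_v)$.
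\end{enumerate}
\end{proposition}

\begin{proof}
Write $\pi=\pi_1(X)$ and $\bar\pi=\pi_1(X_{\bar F})$. Fix $\tau\colon E\to\Qb_2$, and put $V=V_\tau\cA$ and $V'=V_{\bar\tau}\cA$. The sum $W=V\oplus V'$ is a representation of $\pi$.

By Lemma~\ref{mono}, $V$ is irreducible under $\bar\pi$. The determinant of the monodromy over $U$ is a character of order dividing $2p$, so it is trivial on $\bar\pi$. The polarisation identifies $V'$ with the dual of $V$ as a $\bar\pi$-module. Thus $V'\cong V$ under $\bar\pi$, and we may write $W=V\otimes W_0$, where $\bar\pi$ acts trivially on the plane $W_0$.

Conjugation by $\pi$ on $\End_{\bar\pi}(W)=\End(W_0)$ defines a homomorphism $G_F\to\PGL(W_0)$. We claim that its image is finite. The group $G_K$ acts on the line $\Hom_{\bar\pi}(V,V')$ by a character $\psi$, and $V'\cong V\otimes\psi$ on $\pi_1(X_K)$. Restrict this isomorphism to a closed point. By Lemma~\ref{hodge}, both $V$ and $V'$ have Hodge--Tate weights $\{0,1\}$ at every embedding. So all the Hodge--Tate weights of $\psi$ vanish, and $\psi$ has finite order. This proves the claim.

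By Tate's lifting theorem \cite[\S6]{Ser}, the homomorphism lifts to $\beta\colon G_F\to\GL(W_0)$ with finite image. For $g\in\pi$, the operator $g\circ(1\otimes\beta(g))^{-1}$ commutes with $\End(W_0)$. Hence $W\cong\rho\otimes\beta$ for a two-dimensional representation $\rho$ of $\pi$. On $\pi_1(X_K)$ we have $V\cong\rho\otimes\theta$ for a character $\theta$ of $G_K$.

Let $M$ be the number field cut out by $\beta$. Then $\rho\subset W\otimes\beta^\vee$ occurs in the Weil restriction of $\cA$ along $X_M\to X$. Lemma~\ref{cut}, applied over $F(X)$, gives $\cB$ with $V_\lambda\cB\cong\rho$. It is an isogeny factor of an abelian scheme, so it extends over $X$.

Over $X_{\bar F}$, it is a non-zero isogeny factor of a power of $\cA$. The sum of the images of all homomorphisms $\cB\to\cA$ is therefore non-zero, and it is stable under $E$. By irreducibility of the monodromy, it is all of $\cA$. This proves (1).

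For (2), restrict all representations along $P$. By Lemma~\ref{cong} and \eqref{const}, the trace of $V$ on $G_{K_v}$ reduces to $1+\eta$, where $\eta$ is now a Kummer character of $4ab/c^2$. By hypothesis, $\eta$ has order $p$.

Suppose that $\rho|_{G_v}$ is reducible, with constituents $\mu_1$ and $\mu_2$. By linear independence of characters, the reductions of $\theta\mu_1$ and $\theta\mu_2$ on $G_{K_v}$ are $1$ and $\eta$, in some order. So $\eta^{\pm1}$ is the restriction of a character of $G_v$, namely the reduction of $\mu_1/\mu_2$. In particular $\eta$ is invariant under conjugation by $G_v$. But an element of $G_v\smallsetminus G_{K_v}$ inverts $\mu_p$, so it conjugates $\eta$ to $\eta^{-1}$. This is a contradiction.
\end{proof}

\section{The Selmer sections of a twisted Fermat curve}\label{s:main}

\begin{theorem}\label{main}
Let $p\ge5$ be a prime, let $k$ be a totally real field, and let $\fp\mid p$ be a place of $k$ that is unramified over $\QQ$. Let $a,b,c\in k^\times$, and assume that at least one of
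\[
4ab/c^2,\qquad4bc/a^2,\qquad4ca/b^2
\]
is not a $p$-th power in $k_\fp$. Let $s$ be a Selmer section of the curve $X\colon ax^{2p}+by^{2p}+cz^{2p}=0$. Then $P_\fp\in X(k)$. If $P_\fp$ is a cusp, then $P_w=P_\fp$ for all finite places $w$.
\end{theorem}

The proof occupies paragraphs \ref{p:setup}--\ref{p:cusp}.

\spar{p:setup}
After permuting the coordinates, we may assume that $4ab/c^2\notin k_\fp^{\times p}$. Put $F=k(\zeta_p+\zeta_p^{-1})$ and $K=k(\zeta_p)$. The place $\fp$ is totally ramified in $K$. So there is a unique place $v$ of $F$ above it, and $v$ does not split in $K$. The degree of $K_v/k_\fp$ is prime to $p$, so $4ab/c^2\notin K_v^{\times p}$.

The restriction of $s$ to $G_F$ is a Selmer section with $P_v=P_\fp$. Call this point $P$. By Lemma~\ref{mono}, Proposition~\ref{family} and Theorem~\ref{alg}, the point $P$ is algebraic, and the paths $\gamma_\sigma$ are algebraic for $\cA$.

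Exchanging $(a,x)$ with $(b,y)$ replaces $t$ by $1-t$, and does not change $4ab/c^2$. So the same paths are also algebraic for the abelian scheme $\cA'\to X$ that extends $A_{1-t}$.

\spar{p:torelli}
\textbf{The case where $P$ is not a cusp.}
Let $\sigma\in G_F$, and put $t_0=t(P)$ and $t_1=t(\sigma P)$. Lift $\gamma_\sigma$ to a path in the complement of the cusps. Let $g$ be its image in $U_{\bar F}$, which is a path from $t_1$ to $t_0$.

The path $g$ is algebraic for $A_t$. It is also algebraic for $\Jac D_t$. Indeed, the homology of $D_t$ has rank one over $E$, so its Hodge decomposition is flat and its monodromy is finite. Transport along $g$ therefore agrees with transport along a topological path, which is an isomorphism of Hodge structures.

So transport along $g$ is induced by a quasi-isogeny $\Jac C_{t_1}\to\Jac C_{t_0}$. Transport is an isomorphism on integral Tate modules, and it preserves the Weil pairing and the action of $\mu_p\times\mu_2$. Hence this quasi-isogeny is an equivariant isomorphism of principally polarised abelian varieties.

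By Torelli's theorem \cite[Theorem~12.1]{Mil}, it equals $\pm h_*$ for an isomorphism $h\colon C_{t_1}\to C_{t_0}$. Automorphisms of a curve of genus at least two act faithfully on its Jacobian, so $h$ is equivariant as well. It therefore induces an automorphism of the $u$-line that preserves the types \eqref{types} of the branch points. These four types are distinct, because $p\ge5$. So the automorphism fixes $0$, $1$ and $\infty$, and is the identity.

It follows that $t_1=t_0$ and that $h\in\mu_p\times\mu_2$. Thus $g$ is a loop, and it acts on $V_pA_{t_0}$ by an element of $E$. Let $i$ and $j$ be its winding numbers about $0$ and $1$. Lemma~\ref{scalar} gives
\[
i\equiv0\pmod2,\qquad i\equiv3j\pmod p .
\]
The same argument for $\cA'$ gives
\[
j\equiv0\pmod2,\qquad j\equiv3i\pmod p .
\]
Hence $8i\equiv0\pmod p$, and so $i\equiv j\equiv0\pmod{2p}$. This means that every lift of $g$ to $X$ is a loop. Therefore $\sigma P=P$.

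We have shown that $P\in X(F)$. Also $P\in X(k_\fp)$, and $F\cap k_\fp=k$ because $\fp$ is totally ramified in $F$. So $P\in X(k)$.

\spar{p:cusp}
\textbf{The case where $P$ is a cusp.}
The deck group of $X_{\bar F}\to\PP^1$ acts on $\cA$. The stabiliser of $P$ acts $E$-linearly on $\cA_P$, through the local monodromy. By Lemma~\ref{mono}, its generator has two distinct eigenvalues in $E$. So $\End^0_E(\cA_P)$ contains $R=E\times E$, over $\bar F$.

Choose a finite Galois extension $M/k$, containing $K$, over which $P$ and the action of $R$ are defined. For $\sigma\in G_M$, the path $\gamma_\sigma$ acts on $T\cA_P$ by an automorphism of the polarised abelian variety $\cA_P$. There are finitely many such automorphisms, and $\gamma_\sigma$ depends continuously on $\sigma$. After enlarging $M$, we may therefore assume that $s^*T\cA=T\cA_P$ as $G_M$-modules. For every finite place $w$ of $M$, we then have an $E$-linear isomorphism of $G_{M_w}$-modules
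\[
\iota_w\colon T\cA_{P_w}\xrightarrow{\ \sim\ }T\cA_P .
\]

Fix $\tau\colon E\to\Qb_2$. The action of $R$ splits $V_\tau\cA_P$ as a sum of two characters of $G_M$. By Lemma~\ref{hodge} their Hodge--Tate weights differ, so their ratio has infinite order. By Chebotarev's theorem, they take different values on Frobenius for a set of places $w$ of density one. We discard from this set the places above $2$ and the places of bad reduction.

For the remaining $w$, Proposition~\ref{isog} applies to $\cA_{P_w}$ and $\cA_P$ over $M_w$, with $L=E$ and with our $R$. It gives a quasi-isogeny $\phi_w\colon\cA_{P_w}\to\cA_P$ such that $\phi_w=r_w\iota_w$ for a finite id\`ele $r_w$ of $R$. So $\phi_w$ maps $T\cA_{P_w}$ onto $r_w\,T\cA_P$.

By finiteness of class numbers, the lattices $r\,T\cA_P$ form finitely many orbits under $R^\times$. Thus the $\cA_{P_w}$ are geometrically isomorphic to members of a fixed finite set of abelian varieties over $\bar F$. Each of these has only finitely many polarisations of a given degree, up to isomorphism \cite{NN}. Since $\cA$ is not isotrivial, there is a finite subscheme $\Sigma\subset X_M$ such that $P_w\in\Sigma(M_w)$ for a set of places $w$ of density one.

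We now use a theorem of Stoll \cite[Theorem~8.2]{Stoll}.
\begin{quote}
Let $\Sigma$ be a finite subscheme of a curve of positive genus over a number field. If an adelic point survives finite abelian descent, and lies in $\Sigma$ at a set of places of density one, then it agrees with a rational point of $\Sigma$ at all finite places.
\end{quote}
It gives a point of $X(M)$ that equals $P_w$ for all finite places $w$ of $M$. Each $P_w$ is defined over a completion of $k$. So this point is fixed by every decomposition group in $\Gal(M/k)$, and lies in $X(k)$. Theorem~\ref{main} is proved. \qed

\begin{corollary}\label{cor:hasse}
Let $p$, $k$ and $\fp$ be as in Theorem~\ref{main}, and suppose that $2^{p-1}\not\equiv1\pmod{p^2}$. Then the conclusions of that theorem hold for all $a,b,c\in k^\times$. In particular, $X$ satisfies Conjecture~\ref{conj}(1), and the set of points $P_\fp$ arising from Selmer sections is exactly $X(k)$.
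\end{corollary}

\begin{proof}
The product of the three quantities in Theorem~\ref{main} is $2^6$. If all three were $p$-th powers in $k_\fp$, then so would be $2$, since $p\nmid6$. Let $q$ be the order of the residue field of $k_\fp$. As $k_\fp$ is unramified, we would have $2^{q-1}\equiv1\pmod{p^2}$. But $(q-1)/(p-1)$ is prime to $p$, so this gives $2^{p-1}\equiv1\pmod{p^2}$.
\end{proof}

\begin{corollary}\label{cor:covers}
In the situation of Theorem~\ref{main}, let $X'\to X$ be a non-constant morphism of curves over $k$. For every Selmer section of $X'$, the point $P'_\fp$ is algebraic over $k$. If every point of $X(k)$ is a cusp, then $X'$ satisfies Conjecture~\ref{conj}(2).
\end{corollary}

\begin{proof}
A Selmer section of $X'$ induces a Selmer section of $X$, so $P'_\fp$ lies above a point $P\in X(k)$. If $P$ is a cusp, then every $P'_w$ with $w$ finite lies in the fibre of $X'$ over $P$. The theorem of Stoll quoted in paragraph~\ref{p:cusp} then applies.
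\end{proof}

\end{document}
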